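# Mercat's conjecture in every rank for general k-gonal curves of large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Mercat's conjecture, in all ranks, for a very general k-gonal curve of genus g ≥ 48(k−1). We also prove it for every curve of genus g ≥ (k−1)² carrying a primitive pencil of degree k ≥ 7. Further, we determine the order of growth of the best rank-independent lower bound for the higher Clifford indices. It is the square root of the classical Clifford index for arbitrary curves, and it is linear in the genus for very general curves.

## 1. Introduction

Let C be a smooth connected complex projective curve of genus g ≥ 4. For a vector bundle E of rank n put

$$\mu=\frac{\deg E}{n},\qquad \sigma=\frac{h^0(E)}{n}-1,\qquad \operatorname{Cliff}(E)=\mu-2\sigma .$$

The Clifford index Cliffₙ(C) is the minimum of Cliff(E) over semistable bundles of rank n with σ ≥ 1 and μ ≤ g−1. It is denoted γ′ₙ in [LN1, LN2]. Write γ = Cliff₁(C). Direct sums show that Cliffₙ(C) ≤ γ.

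For a real number t ≥ 2, say that C satisfies **(Mₜ)** if every semistable bundle on C satisfies:

- (i) if t ≤ μ ≤ 2g−2−t, then Cliff(E) ≥ t−2;
- (ii) if 1 ≤ μ ≤ t, then σ ≤ (μ−1)/(t−1).

If σ ≥ 1, then μ ≥ 2 by Clifford's theorem, so (ii) forces μ ≥ t. Hence (Mₜ) implies Cliffₙ(C) ≥ t−2.

*Mercat's conjecture* ([M]; see [LN1, Conjecture 3.1]) is (Mₜ) for t = γ+2. It implies Cliffₙ(C) = γ for all n, and it fails on some curves. Newstead [N, Question 3.5] asks for which curves it holds and, more generally, for a good lower bound on Cliffₙ(C).

### Previous results

The best results known to me are the following.

- **All ranks.** The equality Cliffₙ(C) = γ is known for all n when γ ≤ 2 [M, LN1], and for smooth plane curves (Feyzbakhsh–Li [FL]).
- **Rank two.** Equality holds for general curves (Bakker–Farkas [BF]), for general k-gonal curves with g ≥ 4k−4 [LN3], and for all k-gonal curves with g > 2(k−1)(k−2) [FO].
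- **Rank three.** Lange and Newstead [LN2] give a lower bound for Cliff₃. Equality fails for general curves of genus 9 and 11 [LMN].
- **Arbitrary curves.** The best bound valid in all ranks is Cliffₙ(C) ≥ min{γ, 2} [M, LN1].
- **General curves.** Let C be a curve generating the Picard group of a K3 surface. By [FL, Theorem 1.1],
$$\operatorname{Cliff}_n(C)=\tfrac2n\left(g-1-\lfloor g/n\rfloor\right)\qquad(4\le n^2\le g),\tag{1}$$
and Cliffₙ(C) ≥ 2√g − O(1) for all n. These give lower bounds for general curves by semicontinuity.

### New results

**Theorem A.** *Let k ≥ 4 and g ≥ 48(k−1). A very general k-gonal curve of genus g satisfies both parts of Mercat's conjecture in every rank. In particular, Cliffₙ(C) = k−2 for all n. For any fixed rank, "very general" may be replaced by "general".*

Call a map C → ℙ¹ *primitive* if the extension of function fields has no proper intermediate field. Maps of prime degree and simply branched maps are primitive.

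**Theorem B.** *Suppose C has a primitive map to ℙ¹ of degree k ≥ 3, and g ≥ (k−1)·max{k−1, 6}. Then γ = k−2, and C satisfies both parts of Mercat's conjecture in every rank.*

**Theorem C.** *For every curve with g ≥ 36 and γ ≥ 2, and every n,*
$$\operatorname{Cliff}_n(C)\ \ge\ \min\{\sqrt g-1,\ 2\sqrt{\gamma-1}\}\ \ge\ \sqrt{2\gamma}-1 .$$

By (1) with g = n², this is asymptotically optimal up to a factor of 2.

**Theorem D.** *A very general curve of genus g satisfies Cliffₙ(C) ≥ (1/8 − o(1))g for all n, where o(1) tends to 0 as g → ∞ and is independent of n.*

This replaces the rank-independent bound 2√g by one of the correct order, since γ < g/2.

The constant 48 is not optimized, but some restriction on g is necessary by [LMN]. The exact value of Cliffₙ on a general curve is not determined here.

### Method

We follow the strategy used by Lange and Newstead [LN2] in rank three. For small slope, they use an extremal subbundle to turn sections into a constraint from the gonality sequence. For large slope, they split the bundle along a maximal subbundle, using the Mukai–Sakai bound.

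We make both halves independent of the rank. Section 2 treats large slope. For small slope, [LN2] passes to determinants, which loses a factor equal to the rank. Sections 3 and 5 replace this step by two inequalities with no such loss.

The use of kernel bundles to produce nef classes on C × C goes back to Fulger–Murayama [FM]. Section 5 adapts the eigenvalue estimates of Bourguignon–Li–Yau [BLY] and Arezzo–Ghigi–Loi [AGL], the latter based on Wang's balanced maps [W].

Whenever σ > 0, we write
$$\nu=\frac{\mu}{\sigma}=\frac{\deg E}{h^0(E)-n}.$$
Thus Cliff(E) = σ(ν−2) = μ(1−2/ν). If σ ≥ 1, then ν ≤ μ.

## 2. Reduction to small slope

The Mukai–Sakai theorem [MS] says that a bundle E of rank n has, for each 0 < r < n, a subbundle F of rank r with μ(E/F) − μ(F) ≤ g.

**Lemma 2.1.** *Let E be semistable of rank n ≥ 2 and slope μ. There is a proper nonzero subbundle F such that F and E/F are semistable and*
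$$\mu-g/2\ \le\ \mu(F)\ \le\ \mu(E/F)\ \le\ \mu+2g/3 .$$

*Proof.* For a proper nonzero subbundle F of rank r put
$$\delta(F)=r(\mu-\mu(F))=(n-r)(\mu(E/F)-\mu)\ge0 .$$
Let φ(x) = min{x/2, 2(n−x)/3}. Choose F minimizing δ(F)/φ(rk F), and call the minimum τ.

For r = ⌈n/2⌉, Mukai–Sakai gives a subbundle with δ ≤ gr(n−r)/n ≤ gφ(r). Hence τ ≤ g, which gives the slope bounds.

The function ψ(x) = μx − τφ(x) is convex. Every subbundle G satisfies deg G ≤ ψ(rk G), with equality for G = 0, F, E. Convexity on [0, rk F] shows that F is semistable. Convexity on [rk F, n] shows that E/F is semistable. ∎

**Proposition 2.2.** *Let t ≥ 2 and g ≥ 3t+3. Suppose that Cliff(E) ≥ t−2 for every semistable E with σ ≥ 1 and μ ≤ t+g/2. Then part (i) of (Mₜ) holds, and Cliffₙ(C) ≥ t−2 for all n.*

*Proof.* Choose a line bundle L computing γ with r = h⁰(L)−1 minimal. If r ≥ 3, then deg L ≥ 4r−3 by [ELMS, Corollary 3.5]. In all cases, therefore, deg L = γ+2r ≤ 2γ+4. If γ < t−2, then deg L < 2t ≤ t+g/2, contradicting the hypothesis. So γ ≥ t−2.

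We prove (i) by induction on the rank. Since Cliff(E) = Cliff(K_C ⊗ E^∨), we may assume t ≤ μ ≤ g−1. If σ < 1, then Cliff(E) > t−2. If σ ≥ 1 and either n = 1 or μ ≤ t+g/2, we already have the inequality.

In the remaining case, take F from Lemma 2.1. Then μ(F) ≥ t and μ(E/F) ≤ 5g/3−1 ≤ 2g−2−t, so the induction hypothesis applies to F and E/F. Since h⁰(E) ≤ h⁰(F) + h⁰(E/F),
$$n\operatorname{Cliff}(E)\ \ge\ \operatorname{rk}(F)\operatorname{Cliff}(F)+\operatorname{rk}(E/F)\operatorname{Cliff}(E/F)\ \ge\ n(t-2).$$

Finally, every bundle in the definition of Cliffₙ is covered either by the hypothesis or by (i). ∎

## 3. A Castelnuovo bound independent of the rank

**Theorem 3.1.** *Let E be semistable with σ > 0. There is a finite morphism π: C → Y onto a smooth curve, of degree m, such that*
$$m\le\min\{\mu,\nu\},\qquad m^2\,g(Y)\le(\mu-m)(\nu-m).$$

For the hyperplane bundle on a smooth plane curve, with m = 1, the second inequality is an equality.

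*Proof.* We use standard facts about the extreme Harder–Narasimhan slopes. Pullback by a map of smooth curves multiplies μ_min and μ_max by its degree, where constant maps have degree 0. A nonzero map A → B forces μ_min(A) ≤ μ_max(B). If the map is generically surjective, then μ_min(A) ≤ μ_min(B). If it is injective, then μ_max(A) ≤ μ_max(B).

**Step 1: an extremal pair.** Let V = H⁰(E) and 𝒱 = V ⊗ 𝒪_C. Call a pair of subbundles S ⊂ T ⊂ 𝒱 *essential* if there is no subspace W ⊂ V with S ⊂ W ⊗ 𝒪_C ⊂ T. For such a pair, S ≠ 0 and T ≠ 𝒱, and we put
$$a=-\mu_{\min}(S)\ge0,\qquad b=\mu_{\max}(\mathcal V/T)\ge0 .$$

Let M be the kernel of 𝒱 → E. The image has μ_max ≤ μ and degree at most deg E. Also rk M ≥ h⁰(E)−n > 0. Hence μ(M) ≥ −ν. Since H⁰(M) = 0, the maximal destabilizing subbundle of M and M itself form an essential pair with a ≤ ν and b ≤ μ.

Among all essential pairs with a ≤ ν and b ≤ μ, choose (S,T) with a+b minimal and, subject to this, with rk S maximal. This is possible because the denominators of a and b are at most dim V.

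**Step 2.** We prove the following claim.

> Let p, q: Z → C be nonconstant maps from a smooth connected projective curve. If $p^*S\subset q^*T$ in $V\otimes\mathcal O_Z$, then $p^*S=q^*S$.

Put ρ = deg p / deg q. Replacing Z by a finite cover changes neither ρ nor the claim.

First arrange that q is Galois. The saturated sum of the Galois conjugates of $p^*S$ is invariant, so its classifying map to a Grassmannian factors through q. It therefore equals $q^*S'$ for a subbundle S′ ⊂ 𝒱. We have
$$S'\subset T,\qquad \mu_{\min}(S')\ge-\rho a .$$
The pair (S′,T) is essential: if S′ ⊂ W ⊗ 𝒪_C, then $p^*S\subset W\otimes\mathcal O_Z$, so S ⊂ W ⊗ 𝒪_C.

Note that a > 0, because a degree zero subbundle of 𝒱 is constant and S is not constant. Likewise b > 0. Minimality of a+b now gives ρ ≥ 1.

Next arrange instead that p is Galois. The intersection of the conjugates of $q^*T$ is $p^*T'$ for a subbundle T′ ⊃ S. The bundle $p^*(\mathcal V/T')$ injects into the direct sum of the conjugates of $q^*(\mathcal V/T)$. Hence μ_max(𝒱/T′) ≤ b/ρ. The pair (S,T′) is essential, since a constant subbundle of T′ lies in T. Minimality gives ρ ≤ 1.

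Thus ρ = 1. The saturation of S+S′ then has μ_min ≥ −a and forms an essential pair with T. Maximality of rk S gives S′ ⊂ S. Hence $p^*S\subset q^*S'\subset q^*S$, and equality holds because the ranks agree.

**Step 3: a nef class.** Let Y be the normalization of the image of the nonconstant map C → Gr(rk S, V) defined by S. Let π: C → Y be the induced map and m its degree. Then $S=\pi^*S_Y$, with μ_min(S_Y) = −a/m.

On X = Y × C consider the composite
$$s:\ \mathrm{pr}_Y^*S_Y\longrightarrow V\otimes\mathcal O_X\longrightarrow \mathrm{pr}_C^*(\mathcal V/T).$$
It is nonzero, since otherwise the span of all fibres of S would lie in every fibre of T. It vanishes along the graph Γ of π.

Suppose s vanishes along an irreducible curve dominating both factors. Apply Step 2 to the normalization of a component of its preimage in C × C. We obtain πp = πq, so the curve is Γ. Therefore the divisorial part of the zero scheme of s is
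$$D=j\Gamma+D',$$
where j ≥ 1 and D′ is an effective sum of fibres of the two projections.

Let F and F′ be the classes of {y} × C and Y × {x}, and put H = (a/m)F + bF′. The map s induces a map
$$\mathrm{pr}_Y^*S_Y\to\mathrm{pr}_C^*(\mathcal V/T)(-D)$$
with only finitely many zeros. Its pullback to the normalization of any irreducible curve Z ⊂ X is thus nonzero. Comparing slopes gives
$$-\tfrac am\,(F\cdot Z)\ \le\ b\,(F'\cdot Z)-D\cdot Z .$$
So H−D is nef. As D′ and H are nef, H−jΓ is nef, and so is the convex combination H−Γ of H and H−jΓ.

We have Γ·F = m, Γ·F′ = 1 and Γ² = m(2−2g(Y)). Intersecting H−Γ with F and F′ gives b ≥ m and a ≥ m. Finally,
$$0\le (H-\Gamma)^2=\frac2m\Big((a-m)(b-m)-m^2g(Y)\Big).$$
Since a ≤ ν and b ≤ μ, the theorem follows. ∎

**Corollary 3.2.** *Let E be semistable with σ > 0, and suppose that the inequality*
$$(\mu-1)(\nu-1)\ge g\tag{2}$$
*fails. Then:*

*(a) μ, ν ≥ 2 and (μ−2)(ν−2) ≥ 4(gon(C)−3).*

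*(b) If C has a primitive map of degree k to ℙ¹ and g ≥ (k−1)², then μ, ν ≥ k.*

*Proof.* Take π from Theorem 3.1 and put h = g(Y). Since (2) fails, m ≥ 2.

(a) Put u = √h+1. By Cauchy–Schwarz,
$$(\mu-2)(\nu-2)\ge\Big(\sqrt{(\mu-m)(\nu-m)}+m-2\Big)^2\ge(mu-2)^2 .$$
If h = 0, then gon(C) ≤ m and (m−2)² ≥ 4(m−3). If h ≥ 1, then gon(C) ≤ m(h+3)/2, and
$$(mu-2)^2-4\Big(\frac{m(h+3)}2-3\Big)=(m-2)(mu^2-8)\ge0 .$$

(b) Suppose m < k. Then π does not factor through the given map. By primitivity, the function fields of Y and ℙ¹ generate that of C. The Castelnuovo–Severi inequality gives g ≤ mh + (m−1)(k−1). Hence
$$(\mu-1)(\nu-1)\ge m^2h\ge g+(m-1)\big(g-m(k-1)\big)\ge g,$$
a contradiction. So μ, ν ≥ m ≥ k. ∎

## 4. Proofs of Theorems B and C

We first translate these inequalities into bounds on Cliff(E). If (2) holds, then
$$\sigma\le\frac{\mu(\mu-1)}{g+\mu-1},\qquad \operatorname{Cliff}(E)\ge f(\mu):=\frac{\mu(g+1-\mu)}{g+\mu-1}.\tag{3}$$
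If moreover σ ≥ 1, then μ ≥ √g+1.

If μ, ν ≥ 2 and (μ−2)(ν−2) ≥ B ≥ 4, then
$$\operatorname{Cliff}(E)\ge\frac{B\mu}{B+2\mu-4},\tag{4}$$
and the right side is nondecreasing in μ.

**Lemma 4.1.** *Let t ≥ 2.*

*(a) If g ≥ (t−1)·max{t−1, 6}, then f ≥ t−2 on [t, t+g/2].*

*(b) If g ≥ 8(t−1), then f ≥ t−2 on [2t−4, t+g/2].*

*Proof.* With y = g+μ−1, we have f = 3g−1−y−2g(g−1)/y. So f is concave, and it suffices to check the endpoints.

Direct substitution gives f(t) ≥ t−2 when g ≥ (t−1)², and f(2t−4) ≥ t−2 when g ≥ 6t−15.

With x = g/2, the inequality f(t+x) ≥ t−2 is equivalent to
$$x(x-3t+7)\ge2(t-1)^2 .$$
In case (a), x−3t+7 ≥ 4 and 4x ≥ 2(t−1)². In case (b), the left side is at least 4(t−1)(t+3). ∎

**Proof of Theorem B.** Note that g ≥ 3k+3. Let E be semistable with σ ≥ 1 and μ ≤ k+g/2.

If (2) fails, then ν ≥ k by Corollary 3.2(b), so Cliff(E) = σ(ν−2) ≥ k−2. If (2) holds, then μ ≥ √g+1 ≥ k, so Cliff(E) ≥ k−2 by (3) and Lemma 4.1(a).

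Proposition 2.2 gives part (i) for t = k, and Cliffₙ(C) ≥ k−2. The pencil shows that γ = k−2.

For part (ii), let 1 ≤ μ ≤ k and σ > 0. If (2) fails, then μ = k ≤ ν, so σ ≤ 1 as required. If (2) holds, use
$$\mu(k-2)\le k(k-2)\le g-1 .$$
This gives g+μ−1 ≥ μ(k−1), so (3) yields σ ≤ (μ−1)/(k−1). ∎

**Proof of Theorem C.** Put c = min{√g−1, 2√(γ−1)} ≥ 2 and t = c+2. Since t−1 ≤ √g and 6 ≤ √g, Lemma 4.1(a) applies, and g ≥ 3t+3. Let E be semistable with σ ≥ 1 and μ ≤ t+g/2.

If (2) holds, then μ ≥ t and Cliff(E) ≥ f(μ) ≥ c.

Otherwise Corollary 3.2(a) and gon(C) ≥ γ+2 give (μ−2)(ν−2) ≥ c². Since ν ≤ μ, we get μ ≥ c+2. Then (4) with B = c² gives Cliff(E) ≥ c.

Proposition 2.2 proves the first inequality of the theorem. The second follows from g ≥ 2γ+1 and γ ≥ 2. ∎

## 5. A spectral criterion

The Dirichlet energy ∫|du|² of a function on C depends only on the complex structure. Say that C satisfies **(Pₜ)** if there is a smooth nonnegative 2-form ω of total mass 1 such that every smooth real function u satisfies
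$$\int_C|du|^2\ \ge\ 8\pi t\int_C(u-\bar u)^2\,\omega,\qquad\text{where }\ \bar u=\int_C u\,\omega .$$

**Proposition 5.1.** *If C satisfies (Pₜ), then μ+ν ≥ 2t for every semistable bundle E with σ > 0.*

*Proof.* For a nonzero subspace W ⊂ H⁰(E), let r(W) be the rank of the subsheaf it generates. Choose W minimizing r(W)/dim W, and of least dimension subject to this. Let G be the subsheaf generated by W, and put N = dim W and r = rk G. Then G is locally free, and
$$\deg G\le r\mu,\qquad \frac rN\le\frac1{1+\sigma}.\tag{5}$$
Every proper nonzero subspace W′ ⊂ W satisfies
$$r(W')\ge\frac{r\dim W'+1}{N}.\tag{6}$$

*Balancing.* Fix Hermitian metrics on W and G, and let eₓ: W → Gₓ be evaluation. For positive definite Hermitian operators A on W with det A = 1, put
$$\Phi(A)=\int_C\log\det(e_xAe_x^*)\,\omega .$$
We show that Φ attains its minimum.

Let s₁, …, s_N be an orthonormal eigenbasis of A, with eigenvalues a₁ ≥ … ≥ a_N. For an r-element subset I of {1, …, N}, put $a_I=\prod_{i\in I}a_i$ and $s_I=\bigwedge_{i\in I}s_i\in H^0(\det G)$. By Cauchy–Binet,
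$$\det(e_xAe_x^*)=\sum_I a_I|s_I(x)|^2 .$$

Call I *admissible* if |I ∩ [1,j]| ≥ (rj+1)/N for all 0 < j < N. For admissible I, summation by parts gives
$$\log a_I=\sum_{j<N}\Big(|I\cap[1,j]|-\frac{rj}N\Big)\log\frac{a_j}{a_{j+1}}\ \ge\ \frac1N\log\frac{a_1}{a_N}.$$

By (6), the indices j at which the rank generated by s₁, …, s_j increases form an admissible set I with s_I ≠ 0. The space of orthonormal bases is compact, so the maximum of ‖s_I‖ over admissible I has a positive lower bound independent of the basis. Also, the functions log|s|², for s in the unit sphere of H⁰(det G), form a bounded subset of L¹(C). Therefore
$$\Phi(A)\ge\tfrac1N\log(a_1/a_N)-\text{const}.$$
So Φ is proper and has a minimum.

After changing the metric on W, we may assume the minimum is at A = Id. Let $\Pi_x=e_x^*(e_xe_x^*)^{-1}e_x$, the orthogonal projection onto (ker eₓ)^⊥. Differentiating Φ gives ∫tr(ΠB)ω = 0 for all traceless Hermitian B. That is,
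$$\int_C\Pi\,\omega=\frac rN\,\mathrm{Id}.$$

*Energy.* In a local coordinate z, let β dz be the second fundamental form of ker e ⊂ W ⊗ 𝒪_C. With Hilbert–Schmidt norms, the energy density of Π is 4|β|² and the density of c₁(G) is |β|²/π. Hence ∫|dΠ|² = 4π deg G.

Apply (Pₜ) to the coordinates of Π in an orthonormal basis of the Hermitian matrices, and sum. Since tr Π² = r, we obtain
$$4\pi\deg G\ \ge\ 8\pi t\,\Big(r-\frac{r^2}N\Big).$$
By (5), μ ≥ 2tσ/(1+σ), which is equivalent to μ+ν ≥ 2t. ∎

**Theorem 5.2.** *Let t ≥ 4 and g ≥ 8(t−1). Then (Pₜ) implies (Mₜ).*

*Proof.* By Proposition 5.1, a semistable bundle with σ ≥ 1 has μ ≥ t. In particular gon(C) ≥ t. The same proposition gives
$$\sigma\le\frac{\mu}{2t-\mu}\qquad(0\le\mu<2t).\tag{7}$$

We verify the hypothesis of Proposition 2.2. Let σ ≥ 1 and t ≤ μ ≤ t+g/2.

- If μ ≤ 2t−4, then (7) gives
$$\operatorname{Cliff}(E)-(t-2)\ \ge\ \frac{(\mu-t)(2t-4-\mu)}{2t-\mu}\ \ge\ 0 .$$
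- If μ ≥ 2t−4 and (2) holds, then Cliff(E) ≥ t−2 by (3) and Lemma 4.1(b).
- If μ ≥ 2t−4 and (2) fails, then Corollary 3.2(a) lets us apply (4) with B = 4(t−3). At μ = 2t−4, the right side of (4) equals t−2. So Cliff(E) ≥ t−2.

This proves part (i).

For 2 ≤ μ ≤ t, part (ii) follows from (7), because
$$(\mu-1)(2t-\mu)-\mu(t-1)=(\mu-2)(t-\mu)\ge0 .$$
For 1 ≤ μ < 2 and σ > 0, inequality (2) holds by Corollary 3.2(a). Then (3) gives σ ≤ 2(μ−1)/g ≤ (μ−1)/(t−1). ∎

## 6. Covers of the sphere with first eigenvalue 2

**Theorem 6.1.** *For all k ≥ 2 and g ≥ 48(k−1), there is a curve of genus g that has a map of degree k to ℙ¹ and satisfies (Pₖ).*

We use a theorem of Hall, Puder and Sawin [HPS, Theorem 1.2]. It says that a finite connected loopless 4-regular graph has, for each k, a k-sheeted cover whose new adjacency eigenvalues are all at most 2√3. Equivalently, every function c on the vertices of the cover whose sum over each fibre is zero satisfies
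$$\sum_{\text{edges }QQ'}(c_Q-c_{Q'})^2\ \ge\ (4-2\sqrt3)\sum_Q c_Q^2 .\tag{8}$$
In particular, this cover is connected. We transfer (8) to a surface by a discretization argument in the style of Buser and Brooks.

*Proof.* **Step 1: a tiling.** The zeros of R(z) = z⁸+14z⁴+1 are the vertices of a cube inscribed in the Riemann sphere. The metric |R(z)|^{−1/2}|dz|² is flat, has cone angle 3π/2 at these points, and is invariant under the symmetries of the cube. It makes ℙ¹ isometric to the surface of a Euclidean cube.

The real segment |z| ≤ √2−1 joins the midpoints of opposite sides of a face, and R ≥ 1 on it. So the edge length of the cube is at most 2(√2−1).

Let dA₀ be the flat area form, and dA the area form of the unit round metric 4|dz|²/(1+|z|²)². Since
$$|R(z)|\le|z|^8+14|z|^4+1\le(1+|z|^2)^4,$$
we have dA ≤ 4 dA₀.

Divide each face into 4 × 4 squares. This gives a tiling with 96 squares and 98 vertices. The side length ℓ of a square satisfies ℓ² ≤ (√2−1)²/4 < 1/20. The dual graph is connected, loopless and 4-regular.

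**Step 2: inequalities on a square.** Let Q be a flat square of side ℓ, and let w ∈ H¹(Q) have mean w_Q. The Poincaré inequality gives
$$\int_Qw^2\,dA_0\le\ell^2\Big(w_Q^2+\frac1{\pi^2}\int_Q|dw|^2\Big).\tag{9}$$

Let w_e be the mean of w on a side e, and rescale Q to [0,1]². For the right and left sides, w_e − w_Q equals ∫x ∂ₓw and −∫(1−x)∂ₓw respectively. By Bessel's inequality, the sum of their squares is
$$\tfrac12\Big(\int\partial_xw\Big)^2+\tfrac12\Big(\int(2x-1)\partial_xw\Big)^2\le\tfrac12\int(\partial_xw)^2 .$$
Adding the other two sides gives Σₑ(w_e − w_Q)² ≤ ½∫_Q|dw|².

Now replace w_e by the mean w′_e over a subset of e of relative length at least 1−ε, where ε ≤ 1/2. By Cauchy–Schwarz and the trace inequality, |w′_e − w_e| is at most an absolute constant times √ε ‖dw‖_{L²(Q)}. We can therefore fix ε > 0 so that, for all such subsets and all w,
$$\sum_e(w'_e-w_Q)^2\le\frac35\int_Q|dw|^2 .\tag{10}$$

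**Step 3: the cover.** Take a k-sheeted cover of the dual graph satisfying (8), and glue 96k squares according to it. This gives a connected cover of ℙ¹ of degree k, branched only over the 98 vertices. Its genus g₀ satisfies 2g₀−2 ≤ −2k+98(k−1), so g₀ ≤ 48(k−1) ≤ g.

In the interior of one edge of the tiling, choose g−g₀ disjoint closed segments of total relative length at most ε. Over each segment, compose the gluing permutation with a transposition. Each segment adds two simple branch points. We obtain a connected branched cover φ: C → ℙ¹ of degree k and genus g.

The curve C still consists of 96k squares. Two squares adjacent in the covering graph remain glued along the part of their common side that does not lie over the chosen segments. We compute w′_e on this part, so it has the same value from both squares when w is continuous.

**Step 4: the estimate.** Let u be a smooth real function on C. Write $u=\varphi^*v+w$, where v is the average of u over the fibres of φ. The functions v and w are continuous and smooth off finite sets, and w has sum zero on each unramified fibre. Thus the decomposition is orthogonal both in $L^2(\varphi^*dA)$ and for the Dirichlet energy. In particular v and w have finite energy, and so lie in H¹.

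The means w_Q sum to zero over each fibre of the graph cover. For adjacent squares Q, Q′ with common side e,
$$(w_Q-w_{Q'})^2\le2(w_Q-w'_e)^2+2(w_{Q'}-w'_e)^2 .$$
Hence (8) and (10) give
$$(4-2\sqrt3)\sum_Qw_Q^2\le\frac65\int_C|dw|^2 .$$
Combining this with (9) and dA ≤ 4 dA₀,
$$\int_Cw^2\,\varphi^*dA\ \le\ 4\ell^2\Big(\frac{6}{5(4-2\sqrt3)}+\frac1{\pi^2}\Big)\int_C|dw|^2\ \le\ \frac12\int_C|dw|^2,$$
because the bracket is less than 5/2 and 4ℓ² < 1/5.

The first positive eigenvalue of the unit sphere is 2, so $\int|dv|^2\ge2\int(v-\bar v)^2dA$. By orthogonality,
$$\int_C|du|^2\ \ge\ 2\int_C(u-\bar u)^2\,\varphi^*dA .$$
This is (Pₖ) with $\omega=\varphi^*dA/(4\pi k)$. ∎

## 7. Proofs of Theorems A and D

Fix n, d and N. The locus in the moduli space M_g of curves carrying a semistable bundle of rank n and degree d with h⁰ ≥ N is Zariski closed. Indeed, it is constructible by boundedness of semistable bundles. It is stable under specialization by semicontinuity of h⁰ and Langton's theorem [La], which provides a semistable limit over a discrete valuation ring.

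For fixed n, property (Mₜ) involves finitely many degrees. So *(Mₜ) in rank n is a Zariski open condition on M_g.*

**Proof of Theorem A.** The locus of curves of gonality at most k in M_g is irreducible, by the classical irreducibility of Hurwitz spaces. By Theorem 6.1, it contains a curve satisfying (Pₖ). By Theorem 5.2, that curve satisfies (Mₖ) in all ranks.

Hence, for each n, property (Mₖ) holds in ranks 1 and n on a dense open subset of this locus. On that subset, the rank one case and the pencil give γ = k−2, so (Mₖ) is Mercat's conjecture. Intersecting these countably many open subsets gives the statement in all ranks. ∎

**Proof of Theorem D.** By Hide–Magee [HM, Corollary 1.3], there are closed hyperbolic surfaces X_g, one of each genus g, whose first positive Laplace eigenvalue λ₁(X_g) tends to 1/4. The area of X_g is 4π(g−1), so X_g satisfies (Pₜ) for
$$t=\tfrac12(g-1)\min\{\lambda_1(X_g),\tfrac14\}=\big(\tfrac18-o(1)\big)g .$$
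For large g we have t ≥ 4 and g ≥ 8(t−1). By Theorem 5.2, X_g satisfies (Mₜ). By openness, so does a very general curve of genus g. Hence Cliffₙ(C) ≥ t−2 for all n. ∎
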